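\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Levy}{\mathcal{L}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Continuous dependence up to the local limit]{Continuous dependence
estimates for nonlocal convection-diffusion equations up to the local limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^1$ continuous dependence estimates for $BV$ entropy solutions of
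degenerate convection-diffusion equations driven by arbitrary L\'evy operators.
The total variation distance between L\'evy measures, used by Alibaud, Cifani and
Jakobsen, is replaced by a transport cost. We also obtain a H\"older estimate for
the topology of convergence in law, and an explicit bound on the distance to the
local equation. Two optimal rates follow. For the fractional Laplacian of order
$\alpha\uparrow2$ the rate is $(2-\alpha)|\ln(2-\alpha)|$, so that the dependence
on $\alpha$ is not Lipschitz at $\alpha=2$. For monotone difference schemes the
rate is $h^{1/2}$ in every space dimension.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{eq:u}
\partial_t u+\Div f(u)=\Levy^\mu[A(u)]\quad\text{in }Q_T:=\R^d\times(0,T),
\qquad u(\cdot,0)=u_0,
\end{equation}
where
\[
\Levy^\mu[\theta](x):=\int_{\R^d\setminus\{0\}}
\big(\theta(x+z)-\theta(x)-z\cdot D\theta(x)\one_{|z|\le1}\big)\dif\mu(z).
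\]
Our standing assumptions on the data $(f,A,u_0,\mu)$ are
\begin{equation}\label{hyp}
\begin{cases}
f:\R\to\R^d\text{ and }A:\R\to\R\text{ are Lipschitz and vanish at }0,\\
A\text{ is nondecreasing, and }u_0\in L^\infty\cap L^1\cap BV(\R^d),\\
\mu\ge0\text{ is a measure on }\R^d\setminus\{0\}\text{ with }
\int|z|^2\wedge1\dif\mu<\infty .
\end{cases}
\end{equation}
In particular $A$ may be constant on intervals. We compare \eqref{eq:u} with
\begin{equation}\label{eq:v}
\partial_t v+\Div g(v)=\Levy^\nu[B(v)],\qquad v(\cdot,0)=v_0,
\end{equation}
whose data also satisfy \eqref{hyp}, and we compare \eqref{eq:v} with the local
problem
\begin{equation}\label{eq:loc}
\partial_t u+\Div f(u)=\triangle A(u),\qquad u(\cdot,0)=u_0 .
\end{equation}

Well-posedness is due to Cifani and Jakobsen \cite{CJ} for \eqref{eq:u} and to
Carrillo \cite{Car} for \eqref{eq:loc}; see also \cite{KR}. Continuous dependence
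estimates were proved by Cockburn and Gripenberg \cite{CG} for \eqref{eq:loc}, and
by Karlsen and Ulusoy \cite{KU} for linear symmetric L\'evy diffusions. The general
result for \eqref{eq:u} is that of Alibaud, Cifani and Jakobsen \cite{ACJ12}. It
involves the total variation $|\mu-\nu|$, and gives in particular an error of order
\begin{equation}\label{old}
\|f'-g'\|_\infty+\|A'-B'\|_\infty^{1/2}
+\Big(\int|z|^2\wedge1\dif|\mu-\nu|\Big)^{1/2}.
\end{equation}
This is not small for two nearby Dirac masses, nor for two different discrete
Laplacians.

For the fractional Laplacian $-(-\triangle)^{\alpha/2}$, the same authors found the
optimal moduli in \cite{ACJ14}. They proved that the solution is locally Lipschitz
in $\alpha\in(0,2)$ and converges in $L^1_{\rm loc}$ to that of \eqref{eq:loc} as
$\alpha\uparrow2$. They asked whether the convergence holds in $L^1$, what the
optimal rate is, and whether Lipschitz continuity persists at $\alpha=2$. Local
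limits without rates for general operators and $f=0$ can be found in \cite{DEJ}.

The discrete Laplacian is also a L\'evy operator, so the same question arises for
monotone schemes for \eqref{eq:loc}. When $A=0$ they converge at the rate $h^{1/2}$
\cite{Kuz}, which is optimal \cite{TT}. For degenerate nonlinear $A$, the best rates
we know of are due to Karlsen, Risebro and Storr{\o}sten: $h^{1/3}$ for $d=1$
\cite{KRS14} and $h^{2/(19+d)}$ in general \cite{KRS16}.

We prove three estimates under \eqref{hyp} alone. Theorem \ref{th:coupling}
replaces \eqref{old} by the cost of an arbitrary coupling of $A'(\xi)\mu$ and
$B'(\xi)\nu$. Theorem \ref{th:local} compares \eqref{eq:v} with \eqref{eq:loc}. It
answers the three questions of \cite{ACJ14} and gives the rate $h^{1/2}$ for
monotone schemes in all dimensions. Theorem \ref{th:weak} is a H\"older estimate for
arbitrary $\mu,\nu$ in a metric for convergence in law. The two rates obtained from
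Theorem \ref{th:local} are optimal. For Theorem \ref{th:weak} we only show that the
best exponent lies in $[1/6,1/4]$.

The main new ingredients are Lemmas \ref{lem:quantile} and \ref{lem:hessian}. The
first compares a jump with a second derivative, after one solution has been replaced
by its local quantiles. The second shows that $D^2A(u)$ is a finite measure on $Q_T$
for the solution of \eqref{eq:loc}. Together they avoid the analysis of directional
dissipation measures, which is the obstacle described in \cite{KRS16}.

Several ideas are borrowed. The decomposition into levels $\xi$ is that of kinetic
formulations, and was used for continuous dependence in \cite{ACJ14}. Guillen, Mou
and \'Swi\k{e}ch \cite{GMS} used couplings of L\'evy measures to compare viscosity
solutions. Monotone rearrangements were applied to conservation laws in \cite{BBL}.
The interpolation in Lemma \ref{lem:quantile} imitates the Skorokhod embedding, and
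the proof of Theorem \ref{th:weak} is a quantitative Trotter--Kato argument based on
Yosida approximations.

Section \ref{sec:prelim} collects the known facts we use, and the results are stated
in Section \ref{sec:main}. Sections \ref{sec:aux} and \ref{sec:proofs} contain the
lemmas and the proofs of the upper bounds. The lower bounds are proved in the
appendix.

\subsection*{Notation}
We write $\|\cdot\|_1$ and $\|\cdot\|_T$ for the norms of $L^1(\R^d)$ and
$C([0,T];L^1)$, and $\omega_u$ for the modulus of continuity of
$u\in C([0,T];L^1)$. Matrices carry the Frobenius norm,
$\partial_z^2:=(z\cdot D)^2$, and $\sgn0:=0$. The Gaussian density with covariance
$\eps^2I$ is denoted by $\phi_\eps$, and
\[
\langle\Psi\rangle:=\iint\Psi(x,y)\,\phi_\eps(x-y)\dif x\dif y .
\]
We will often use that $\|z\cdot D\phi_\eps\|_1\le|z|/\eps$ and
$\langle|\psi(x)-\psi(y)|\rangle\le\eps|\psi|_{BV}$.

\section{Entropy formulation and well-posedness}\label{sec:prelim}

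Let $q_F(u,k):=\sgn(u-k)(F(u)-F(k))$. We call
$u\in L^\infty(Q_T)\cap C([0,T];L^1)$ a \emph{Kruzhkov solution with flux $F$ and
source $S$} if, in the sense of distributions,
\begin{equation}\label{kru}
\partial_t|u-k|+\Div q_F(u,k)\le\sgn(u-k)\,S\qquad\text{for all }k\in\R .
\end{equation}
If $\mu$ is finite, then $\Levy^\mu=J^\mu+b^\mu\cdot D$ with
\[
J^\mu\theta:=\int\big(\theta(\cdot+z)-\theta\big)\dif\mu(z),\qquad
b^\mu:=-\int_{|z|\le1}z\dif\mu(z).
\]
The entropy solution of \eqref{eq:u} is then the Kruzhkov solution with flux
$f-b^\mu A$ and source $J^\mu A(u)$. For general $\mu$, the entropy solution of
\cite{CJ} is the limit in $C([0,T];L^1)$, as $\rho\downarrow0$, of the solutions
for the \emph{truncated} measures $\one_{|z|>\rho}\,\mu$
\cite[Theorem 3.4]{ACJ12}.

An entropy solution of \eqref{eq:loc} is a function
$u\in L^\infty(Q_T)\cap C([0,T];L^1)$ with $DA(u)\in L^2(Q_T)$ and
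\[
\partial_t|u-k|+\Div q_f(u,k)\le\triangle|A(u)-A(k)|\qquad\text{for all }k\in\R.
\]

Both problems have unique entropy solutions \cite{CJ,Car,KR}. The solution maps
preserve order, are $L^1$ contractions and commute with translations. Hence
\begin{equation}\label{apriori}
\|u(t)\|_1\le\|u_0\|_1,\quad|u(t)|_{BV}\le|u_0|_{BV},\quad
\|u(\cdot+z,t)-u(\cdot,t)\|_1\le\|u_0(\cdot+z)-u_0\|_1 .
\end{equation}
The solution of \eqref{eq:loc} also satisfies
\begin{equation}\label{time}
\|u(t)-u(s)\|_1\le|u_0|_{BV}\Big(\|f'\|_\infty|t-s|
+C_d\|A'\|_\infty^{1/2}\,|\sqrt t-\sqrt s|\Big).
\end{equation}
This follows from \cite{CG} by rescaling time; see \cite[Section 3]{ACJ14}.

\begin{remark}\label{rem:smooth}
We say that the data are \emph{smooth} if $u_0\in C_c^\infty$, the functions $f,A$
are smooth with bounded derivatives, and $\inf A'>0$. The solution of \eqref{eq:loc}
is then classical, and it decays exponentially together with its derivatives. General
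data are approximated by smooth ones by mollifying, cutting off $u_0$, and adding
$\xi/n$ to $A(\xi)$. This can be done so that $\|f'\|_\infty$, $\|A'\|_\infty$ and
$|u_0|_{BV}$ converge. The corresponding solutions of \eqref{eq:loc}, or of
\eqref{eq:u} with a fixed finite $\mu$, converge in $C([0,T];L^1_{\rm loc})$. Indeed,
they are bounded in $BV$ and equicontinuous in time, and every limit is an entropy
solution.
\end{remark}

\section{Main results}\label{sec:main}

A \emph{coupling} of two L\'evy measures $\mu,\nu$ is a measure $\gamma\ge0$ on
$\R^{2d}\setminus\{0\}$ such that $\gamma(E\times\R^d)=\mu(E)$ and
$\gamma(\R^d\times E)=\nu(E)$ for all Borel sets $E\subseteq\R^d\setminus\{0\}$.
Mass may thus be sent to the origin or taken from it. For $(z,z')\in\R^{2d}$ we write
$h:=z-z'$.

\begin{theorem}[Dependence on the nonlinearities and the measure]\label{th:coupling}
Let $u$ and $v$ be the entropy solutions of \eqref{eq:u} and \eqref{eq:v}, and let
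$T,r>0$. For a.e.\ $\xi\in\R$, let $\gamma_\xi$ be a coupling of $A'(\xi)\mu$ and
$B'(\xi)\nu$, and set
\[
\beta_\xi:=g'(\xi)-f'(\xi)+\int\big(h\one_{|h|\le r}-z\one_{|z|\le1}
+z'\one_{|z'|\le1}\big)\dif\gamma_\xi .
\]
Then
\begin{align*}
\|u-v\|_T\le{}&\|u_0-v_0\|_1+|u_0|_{BV}\,T\esssup_\xi|\beta_\xi|
+2|u_0|_{BV}\Big(T\esssup_\xi\int_{|h|\le r}|h|^2\dif\gamma_\xi\Big)^{1/2}\\
&+2T\esssup_\xi\int_{|h|>r}\big(|h|\,|u_0|_{BV}\big)\wedge\big(2\|u_0\|_1\big)
\dif\gamma_\xi .
\end{align*}
If the images of all the $\gamma_\xi$ under $h$ are bounded by one measure $m$, the
last term can be replaced by $T\int_{|h|>r}\|u_0(\cdot+h)-u_0\|_1\dif m(h)$.
\end{theorem}

To state the second result, set
\[
Q_\nu:=\frac12\int_{|z|\le1}z\otimes z\dif\nu(z),\qquad
K_T:=C_d\,|u_0|_{BV}\Big(\sqrt{T\|A'\|_\infty}+T\|f'\|_\infty\Big),
\]
where $C_d$ is a large enough constant depending only on $d$.

\begin{theorem}[Distance to the local equation]\label{th:local}
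Let $u$ be the entropy solution of \eqref{eq:loc}, and $v$ that of \eqref{eq:v} with
$(g,B)=(f,A)$. Then for all $T,\eps>0$,
\begin{align*}
\|u-v\|_T\le{}&\|u_0-v_0\|_1+2\eps|u_0|_{BV}
+K_T\Big(|I-Q_\nu|+\int_{|z|\le1}|z|^2\Big(1\wedge\frac{|z|}\eps\Big)\dif\nu\Big)\\
&+T\|A'\|_\infty\int_{|z|>1}\|u_0(\cdot+z)-u_0\|_1\dif\nu(z).
\end{align*}
\end{theorem}

The third result uses the distance of Zolotarev type
\[
\zeta(\mu,\nu):=\sup\big\{|\Levy^\mu[\theta](0)-\Levy^\nu[\theta](0)|:\
\|\theta\|_{C_b^3(\R^d)}\le1\big\}.
\]

\begin{theorem}[Dependence on the measure in the weak topology]\label{th:weak}
Let $u$ and $v$ be the entropy solutions of \eqref{eq:u} and \eqref{eq:v} with
$(g,B,v_0)=(f,A,u_0)$. Then
\[
\|u-v\|_T\le C\,\zeta(\mu,\nu)^{1/6},
\]
where $C$ depends only on $d$, $T$ and upper bounds for $\|f'\|_\infty$,
$\|A'\|_\infty$, $\|u_0\|_1$, $|u_0|_{BV}$ and $\int|z|^2\wedge1\dif(\mu+\nu)$.
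\end{theorem}

We now give two applications of Theorem \ref{th:local}. Let $u^\alpha$ denote the
entropy solution of \eqref{eq:u} with $\Levy^\mu=-(-\triangle)^{\alpha/2}$.

\begin{corollary}[The limit $\alpha\uparrow2$]\label{cor:alpha}
Let $u$ be the entropy solution of \eqref{eq:loc}. There is a constant $C$, depending
only on $d$, $T$ and the data, such that
\[
\|u^\alpha-u\|_T\le C\,(2-\alpha)\ln\frac{e}{2-\alpha}
\qquad\text{for all }\alpha\in[1,2).
\]
\end{corollary}

\begin{proof}
Let $s=2-\alpha$. The L\'evy measure is $\nu=c_{d,\alpha}|z|^{-d-\alpha}\dif z$, and
\[
\frac{c_{d,\alpha}}{s}=\frac{2^{\alpha-2}\alpha\,\Gamma(\frac{d+\alpha}2)}
{\pi^{d/2}\,\Gamma(2-\frac\alpha2)},\qquad
Q_\nu=\frac{c_{d,\alpha}}{s}\,\frac{|S^{d-1}|}{2d}\,I .
\]
Thus $Q_\nu$ is smooth in $\alpha\in[1,2]$ and equals $I$ at $\alpha=2$, so that
$|I-Q_\nu|+\nu(\{|z|>1\})\le Cs$. For $\eps=s$, the remaining integral in Theorem
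\ref{th:local} is at most $Cs\int_0^1(1\wedge r/s)\,r^{-1}\dif r=Cs\ln(e/s)$.
\end{proof}

Next, let $D_i^\pm$ be the forward and backward difference quotients with step
$h\in(0,1]$ in the direction $e_i$. Let $F_i(a,b)$ be Lipschitz, nondecreasing in $a$
and nonincreasing in $b$, with $F_i(a,a)=f_i(a)$. Define
\[
\mathcal S_h[v]:=\sum_{i=1}^d\Big(D_i^-D_i^+A(v)-D_i^-F_i\big(v,v(\cdot+he_i)\big)\Big).
\]

\begin{corollary}[Monotone schemes]\label{cor:scheme}
Let $u$ be the entropy solution of \eqref{eq:loc}, and let $v^0$ be given by the
averages of $u_0$ over the cells of the grid. The solution of
$\partial_tv=\mathcal S_h[v]$, $v(0)=v^0$, satisfies
\[
\|u-v\|_T\le C\sqrt h .
\]
The explicit scheme $v^{n+1}=v^n+\Delta t\,\mathcal S_h[v^n]$ satisfies
$\|u(n\Delta t)-v^n\|_1\le C\sqrt h$ for $n\Delta t\le T$, provided that it is
monotone and $\Delta t\le h^2$. Here $C$ depends only on $d$, $T$, $|u_0|_{BV}$ and
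the Lipschitz constants of $A$ and the $F_i$.
\end{corollary}

\begin{theorem}[Optimality]\label{th:opt}
Let $d=T=1$. There is a constant $c>0$ with the following properties.
\begin{itemize}
\item[(i)] There are data $(f,A,u_0)$ such that
$\|u^\alpha-u\|_T\ge c\,(2-\alpha)|\ln(2-\alpha)|$ for all $\alpha$ close to $2$. In
particular, $\alpha\mapsto u^\alpha$ is not Lipschitz at $\alpha=2$.
\item[(ii)] Let $\nu=h^{-2}(\delta_h+\delta_{-h})$ with $h=6N^{-2}$ and $N\ge6$ an
integer. There are data with $v_0=u_0$, and with $\|f'\|_\infty$, $\|A'\|_\infty$,
$\|u_0\|_1$ and $|u_0|_{BV}$ bounded independently of $N$, for which the solutions in
Theorem \ref{th:local} satisfy $\|u-v\|_T\ge c\sqrt h$.
\item[(iii)] Theorem \ref{th:weak} fails for every exponent larger than $1/4$.
\end{itemize}
\end{theorem}

\subsection*{Further discussion}

\begin{example}
In Theorem \ref{th:coupling}, put the common part of $A'(\xi)\mu$ and $B'(\xi)\nu$ on
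the diagonal and couple the rest with the origin. This gives Theorems 3.3 and 3.4 of
\cite{ACJ12}, up to numerical constants, and our constants do not depend on $d$.
Other couplings can do much better. If $\mu=\delta_z$, $\nu=\delta_{z'}$ with
$|z|,|z'|>1$, and the other data agree, the error is $O(|z-z'|)$, whereas
\eqref{old} does not tend to $0$ as $z'\to z$.
\end{example}

\begin{example}
Let $\mu=\nu$ be any symmetric $\alpha$-stable L\'evy measure with $\alpha\in(1,2)$.
Let $\gamma_\xi$ be the image of $\mu$ under
$z\mapsto(A'(\xi)^{1/\alpha}z,B'(\xi)^{1/\alpha}z)$, and take
$r=T^{1/\alpha}\|(A')^{1/\alpha}-(B')^{1/\alpha}\|_\infty$. The diffusion then
contributes $O(r|u_0|_{BV})$ to the error. This is the optimal modulus found in
\cite{ACJ14} for the fractional Laplacian.
\end{example}

\begin{remark}
By \cite[Theorem 8.7]{Sato}, the L\'evy processes generated by $\Levy^{\nu_n}$
converge in law to the Brownian motion generated by $\triangle$ if and only if
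$Q_{\nu_n}\to I$ and $\nu_n(\{|z|>r\})\to0$ for all $r>0$. Theorem \ref{th:local}
gives a rate for every such sequence. By the same theorem and Arzel\`a--Ascoli,
$\zeta(\mu_n,\mu)\to0$ if and only if the corresponding processes converge in law.
The linear equation shows that no weaker convergence can imply convergence of the
solutions.
\end{remark}

\begin{remark}
Two questions remain open. We do not know whether Theorem \ref{th:weak} holds with
the exponent $1/4$. Also, Theorem \ref{th:opt} shows that Theorem \ref{th:local} is
sharp for the fractional and the discrete Laplacian, but we do not claim that it is
sharp for each individual $\nu$.
\end{remark}

\section{Auxiliary results}\label{sec:aux}

The first lemma is a standard form of Kuznetsov's lemma \cite{Kuz,BP,ACJ12}.

\begin{lemma}\label{lem:kuz}
Let $u,v$ be Kruzhkov solutions with Lipschitz fluxes $F,G$ and sources
$S,S'\in C([0,T];L^1)$, and assume that $|u(t)|_{BV}\le|u_0|_{BV}$. For $u=u(x,t)$,
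$v=v(y,s)$ and $\sigma=\sgn(u-v)$, let
\[
\mathcal I(t,s):=\iint(q_F-q_G)(u,v)\cdot D\phi_\eps(x-y)\dif x\dif y
+\big\langle\sigma\,(S(x,t)-S'(y,s))\big\rangle .
\]
If $\mathcal I(t,s)\le e(t)$ for all $t,s$, with $e\ge0$, then
\begin{equation}\label{kuz}
\|u-v\|_T\le\|u_0-v_0\|_1+2\eps|u_0|_{BV}+\int_0^Te(t)\dif t .
\end{equation}
Suppose instead that \eqref{kru} holds for $v$ only with additional terms
$\partial_tE_k+\Div E_k'$, where $E_k\in C([0,T];L^1)$, $|E_k|+|E_k'|\le E$ and
$\sup_t\|E(t)\|_1\le\kappa$. Then \eqref{kuz} holds for any $\delta>0$ after adding
\[
C_d\big(\omega_u(\delta)+\omega_v(\delta)+\kappa(1+T/\delta+T/\eps)\big)
\]
to its right-hand side.
\end{lemma}

\begin{proof}
It suffices to estimate the difference at time $T>\delta$. Let $\theta_\delta$ be an
even mollifier supported in $(-\delta,\delta)$. Test \eqref{kru} for $u$ with
$k=v(y,s)$, and for $v$ with $k=u(x,t)$, against
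$\theta_\delta(t-s)\phi_\eps(x-y)$. Integrate in the remaining variables and add.
The time derivatives cancel, and the interior terms sum to
$\iint\theta_\delta(t-s)\,\mathcal I\dif t\dif s\le\int_0^Te$. The terms at time $T$
differ from $\|u(T)-v(T)\|_1$ by at most
$\eps|u_0|_{BV}+\omega_u(\delta)+\omega_v(\delta)$, and similarly at time $0$. The
additional terms contribute at most $C_d\kappa(1+T/\delta+T/\eps)$. If $\kappa=0$,
let $\delta\downarrow0$.
\end{proof}

For $\xi\ne0$, let $u_\xi:=\one_{0<\xi<u}-\one_{u\le\xi<0}$. If $F$ is Lipschitz and
$F(0)=0$, then
\begin{equation}\label{levels}
F(u)=\int F'(\xi)\,u_\xi\dif\xi,\qquad q_F(u,v)=\int F'(\xi)\,|u_\xi-v_\xi|\dif\xi .
\end{equation}
We also have $\int|u_\xi-v_\xi|\dif\xi=|u-v|$ and, by the coarea formula,
$\int|u_\xi|_{BV}\dif\xi=|u|_{BV}$. The next lemma is a Kato inequality for two
different jumps.

\begin{lemma}\label{lem:kato}
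Let $u\in L^1\cap BV(\R^d)$, $v\in L^1(\R^d)$ and $\sigma=\sgn(u(x)-v(y))$. Set
$P_\xi:=|u_\xi|_{BV}$ and
$\Phi_\xi(h):=\langle|u_\xi(x+h)-v_\xi(y)|\rangle$. Then for all $z,z'$,
\begin{equation}\label{kato}
\big\langle\sigma(u_\xi(x+z)-u_\xi(x))\big\rangle
-\big\langle\sigma(v_\xi(y+z')-v_\xi(y))\big\rangle\le\Phi_\xi(z-z')-\Phi_\xi(0).
\end{equation}
Moreover,
\begin{equation}\label{Phi}
|\Phi_\xi(h)-\Phi_\xi(0)|\le\|u_\xi(\cdot+h)-u_\xi\|_1,\quad
|D\Phi_\xi|\le P_\xi,\quad\operatorname{Lip}(D\Phi_\xi)\le P_\xi/\eps .
\end{equation}
\end{lemma}

\begin{proof}
Since $u\mapsto u_\xi$ is nondecreasing,
$\sigma(u_\xi(x)-v_\xi(y))=|u_\xi(x)-v_\xi(y)|$. Together with $|\sigma|\le1$ and the
translation $(x,y)\to(x-z',y-z')$, this gives \eqref{kato}. The first bound in
\eqref{Phi} is the triangle inequality. The others hold because $\Phi_\xi$ is the
convolution of $\phi_\eps$ with the $P_\xi$-Lipschitz function
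$h\mapsto\|u_\xi(\cdot+h)-v_\xi\|_1$.
\end{proof}

We now compare a jump with a second derivative. It is essential that no regularity
is required of $\omega$, and that only two derivatives of $w$ appear.

\begin{lemma}\label{lem:quantile}
Let $w\in C^2\cap W^{2,1}(\R^d)$, $\omega\in L^1\cap L^\infty(\R^d)$ and
$\sigma=\sgn(w(x)-\omega(y))$. Then for all $z\in\R^d$,
\[
\Big\langle\sigma\Big(z\cdot Dw(x)+\tfrac12\partial_z^2w(x)
-\big(\omega(y+z)-\omega(y)\big)\Big)\Big\rangle
\le\Big(1\wedge\frac{|z|}\eps\Big)\|\partial_z^2w\|_1 .
\]
\end{lemma}

\begin{proof}
Denote the left-hand side by $\Lambda$.

\medskip\noindent\textbf{1.} \emph{Rearrangement.}
Let $\pi_x$ be the law of $\omega(y)$ under the probability measure
$\phi_\eps(x-y)\dif y$. Let $p\in(0,1)\mapsto W(x,p)$ be its nondecreasing quantile
function. Note that $\iint|W|\dif x\dif p=\|\omega\|_1$, and that $\omega(y+z)$ has
law $\pi_{x+z}$. For $k\in\R$ the function $\sgn(\cdot-k)$ is nondecreasing, so the
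Hardy--Littlewood inequality gives
\[
\int\sgn(\omega(y)-k)\,\omega(y+z)\,\phi_\eps(x-y)\dif y
\le\int_0^1\sgn(W(x,p)-k)\,W(x+z,p)\dif p .
\]
We use this with $k=w(x)$. The other terms of $\Lambda$ depend only on $\pi_x$. Set,
for $s\in[0,1]$,
\[
H(s)=H(s;x,p):=w(x+sz)-(1-s)W(x,p)-sW(x+z,p).
\]
We obtain
\begin{equation}\label{q1}
\Lambda\le\iint\sgn H(0)\,\Big(H'(0)+\tfrac12\partial_z^2w(x)\Big)\dif x\dif p .
\end{equation}

\noindent\textbf{2.} \emph{Convexity along the jump.}
Apply Taylor's formula to $\sqrt{H^2+\delta^2}$, drop the nonnegative term containing
$(H')^2$, and let $\delta\downarrow0$. This gives
\[
\sgn H(0)\,H'(0)+\int_0^1(1-s)\sgn H(s)\,\partial_z^2w(x+sz)\dif s\le|H(1)|-|H(0)| .
\]
Since $H(1;x,p)=H(0;x+z,p)$, the right-hand side has integral zero in $(x,p)$. We
translate $x$ by $-sz$ in the integral term and insert the result in \eqref{q1}:
\begin{equation}\label{q2}
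\Lambda\le\int_0^1(1-s)\int\partial_z^2w(x)\,\Theta_s(x)\dif x\dif s .
\end{equation}
Here, with $x_1=x-sz$ and $x_2=x+(1-s)z$,
\[
\Theta_s(x):=\int_0^1\Big[\sgn\big(w(x)-W(x,p)\big)
-\sgn\big(w(x)-(1-s)W(x_1,p)-sW(x_2,p)\big)\Big]\dif p .
\]

\noindent\textbf{3.} \emph{A bound that is uniform in the level.}
We have $\sgn(k-W)=\one_{W<k}+\one_{W\le k}-1$. The sets $\{p:W(x,p)<k\}$ and
$\{p:W(x,p)\le k\}$ are intervals starting at $0$, of lengths $\pi_x((-\infty,k))$
and $\pi_x((-\infty,k])$. For any Borel set $E$,
\[
|\pi_x(E)-\pi_{x'}(E)|\le\tfrac12\|\phi_\eps(x-\cdot)-\phi_\eps(x'-\cdot)\|_1
\le\frac{|x-x'|}{2\eps}.
\]
Hence for every $k$,
\[
\int_0^1\big|\sgn(k-W(x,p))-\sgn(k-W(x',p))\big|\dif p\le\frac{|x-x'|}\eps .
\]
The second sign in $\Theta_s$ lies between $\sgn(w(x)-W(x_1,p))$ and
$\sgn(w(x)-W(x_2,p))$. Therefore
$|\Theta_s(x)|\le(|x-x_1|+|x-x_2|)/\eps=|z|/\eps$. Since also $|\Theta_s|\le2$, the
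lemma follows from \eqref{q2}.
\end{proof}

For $d>1$, an $L^1$ bound on the Laplacian does not control the Hessian. The missing
derivatives are supplied by the term that one discards in the usual proof of the $BV$
estimate.

\begin{lemma}\label{lem:hessian}
The entropy solution of \eqref{eq:loc} satisfies
$\int_0^T|DA(u(t))|_{BV}\dif t\le K_T$.
\end{lemma}

\begin{proof}
By Remark \ref{rem:smooth} and lower semicontinuity, we may assume that the data are
smooth. Let $w=A(u)$, $a=A'(u)$ and $p=Du$. By the equation and \eqref{time},
\begin{equation}\label{trace}
\int_0^T\|\triangle w\|_1\dif t
\le|u_0|_{BV}\Big(2T\|f'\|_\infty+C_d\sqrt{T\|A'\|_\infty}\Big).
\end{equation}
Differentiating the equation gives
$\partial_tp_i+\Div(f'(u)p_i)=\triangle(ap_i)$. Let
$|p|_\delta=\sqrt{|p|^2+\delta^2}$ and
$M_\delta=(I-p\otimes p/|p|_\delta^2)/|p|_\delta$. We multiply by $p_i/|p|_\delta$,
sum, and integrate by parts:
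\[
\frac{\mathrm d}{\mathrm dt}\int(|p|_\delta-\delta)\dif x
+\sum_j\int a\,\partial_jp\cdot M_\delta\partial_jp\dif x
=\sum_j\int(f_j'(u)-\partial_ja)\,\partial_jp\cdot M_\delta p\dif x .
\]
The vector $M_\delta p=\delta^2p/|p|_\delta^3$ is bounded by $1$ and tends to $0$
pointwise as $\delta\downarrow0$. So the right-hand side tends to $0$ in $L^1(0,T)$.
Where $p\neq0$, let $\Pi$ be the orthogonal projection onto $p^\perp$. Then
$M_\delta\ge\Pi/|p|_\delta$, and Fatou's lemma gives
\[
\iint_{\{p\ne0\}}a\,\frac{|\Pi D^2u|^2}{|p|}\dif x\dif t\le|u_0|_{BV}.
\]
Now $D^2w=aD^2u+A''(u)\,p\otimes p$, so that $\Pi D^2w=a\,\Pi D^2u$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{tangent}
\iint_{\{p\ne0\}}|\Pi D^2w|\dif x\dif t
\le\Big(|u_0|_{BV}\iint a|p|\dif x\dif t\Big)^{1/2}
\le|u_0|_{BV}\sqrt{T\|A'\|_\infty}.
\end{equation}
In an orthonormal basis containing $p/|p|$, the matrix $\Pi D^2w$ determines all but
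one diagonal entry of the symmetric matrix $D^2w$. Hence
$|D^2w|\le|\triangle w|+C_d|\Pi D^2w|$ where $p\ne0$. On $\{p=0\}$ we have $Dw=0$, so
$D^2w=0$ a.e.\ there. We conclude by \eqref{trace} and \eqref{tangent}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:coupling}}
Let $0<\rho<1$, and let $u,v$ denote for now the solutions for the truncated measures.
We apply Lemma \ref{lem:kuz}, with the notation of Lemma \ref{lem:kato} for $u(t)$
and $v(s)$.

\medskip\noindent\textbf{1.} \emph{Cutting into levels.}
By \eqref{levels}, $\mathcal I=\int\mathcal I_\xi\dif\xi$, and the fluxes contribute
$(G'-F')(\xi)\cdot D\Phi_\xi(0)$ to $\mathcal I_\xi$. Set
\[
c:=z\one_{|z|\le1}-z'\one_{|z'|\le1},\qquad
\ell:=z\one_{|z|\le\rho}-z'\one_{|z'|\le\rho}.
\]
Then $(G'-F')(\xi)=(g'-f')(\xi)-\int(c-\ell)\dif\gamma_\xi$. For the sources, apply
\eqref{kato} to the jumps $z\one_{|z|>\rho}$ and $z'\one_{|z'|>\rho}$, whose
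difference is $h-\ell$, and integrate against $\gamma_\xi$. We find that
\[
\mathcal I_\xi\le(g'-f')(\xi)\cdot D\Phi_\xi(0)
+\int\big(\Phi_\xi(h-\ell)-\Phi_\xi(0)-(c-\ell)\cdot D\Phi_\xi(0)\big)\dif\gamma_\xi .
\]

\noindent\textbf{2.} \emph{Removing the truncation.}
By \eqref{Phi}, replacing $\ell$ by $0$ changes the integrand by at most
$C_\eps P_\xi|\ell|\,(|\ell|+|h|\wedge1)$. Uniformly in $\xi$, the integral
$\int|h|^2\wedge1\dif\gamma_\xi$ is bounded, and
$\int|\ell|^2\dif\gamma_\xi\le C\int_{|z|\le\rho}|z|^2\dif(\mu+\nu)$. So the integral
changes by $o(1)P_\xi$ as $\rho\downarrow0$. Adding and subtracting
$\one_{|h|\le r}\,h\cdot D\Phi_\xi(0)$, and using \eqref{Phi} again, we get
\[
\mathcal I_\xi\le P_\xi\Big(|\beta_\xi|+\frac1{2\eps}\int_{|h|\le r}|h|^2\dif\gamma_\xi
+o(1)\Big)+\int_{|h|>r}\|u_\xi(\cdot+h)-u_\xi\|_1\dif\gamma_\xi .
\]

\noindent\textbf{3.} \emph{Conclusion.}
We may assume that $u_0\ne0$. Then
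\[
\|u_\xi(\cdot+h)-u_\xi\|_1\le\Big(\frac{P_\xi}{|u_0|_{BV}}
+\frac{\|u_\xi\|_1}{\|u_0\|_1}\Big)
\Big[\big(|h|\,|u_0|_{BV}\big)\wedge\big(2\|u_0\|_1\big)\Big].
\]
By \eqref{apriori}, $\int P_\xi\dif\xi\le|u_0|_{BV}$, and the first factor above has
integral at most $2$ in $\xi$. We insert these bounds in \eqref{kuz}, let
$\rho\downarrow0$, and minimize over $\eps$. For the last assertion, bound the
integral over $\{|h|>r\}$ by the one against $m$, integrate first in $\xi$, and use
\eqref{apriori}. \qed

\subsection{Proof of Theorem \ref{th:local}}
By truncation we may assume that $\nu$ is finite, and by Remark \ref{rem:smooth} that
$(f,A,u_0)$ are smooth. Let $w=A(u)$ and $\omega=A(v)$. Since $A$ is strictly
increasing, $\sigma=\sgn(w(x,t)-\omega(y,s))$. Both $u$ and $v$ are Kruzhkov solutions
with flux $f-b^\nu A$, and their sources are $S=\triangle w-b^\nu\cdot Dw$ and
$S'=J^\nu\omega$. Thus $\mathcal I=\langle\sigma(S-S')\rangle$, where
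\begin{align*}
S-S'={}&\int_{|z|\le1}\Big(z\cdot Dw(x)+\tfrac12\partial_z^2w(x)
-\big(\omega(y+z)-\omega(y)\big)\Big)\dif\nu(z)\\
&+(I-Q_\nu):D^2w(x)-\int_{|z|>1}\big(\omega(y+z)-\omega(y)\big)\dif\nu(z).
\end{align*}
Lemma \ref{lem:quantile} applies to the first integral. For the last one,
\[
-\big\langle\sigma(\omega(y+z)-\omega(y))\big\rangle
\le\big\langle|w(x)-\omega(y+z)|-|w(x)-\omega(y)|\big\rangle\le\|w(\cdot+z)-w\|_1 .
\]
By \eqref{apriori} it follows that
\begin{equation}\label{Iloc}
\begin{split}
\mathcal I(t,s)\le{}&\|D^2w(t)\|_1\Big(|I-Q_\nu|
+\int_{|z|\le1}|z|^2\Big(1\wedge\frac{|z|}\eps\Big)\dif\nu\Big)\\
&+\|A'\|_\infty\int_{|z|>1}\|u_0(\cdot+z)-u_0\|_1\dif\nu .
\end{split}
\end{equation}
Lemmas \ref{lem:kuz} and \ref{lem:hessian} complete the proof. \qed

\subsection{Proof of Corollary \ref{cor:scheme}}
We let both schemes act on all of $L^1\cap L^\infty(\R^d)$. They are monotone,
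conservative and translation invariant, hence $L^1$ contractions that do not increase
the total variation \cite{CM}. Since $\|v^0-u_0\|_1\le Ch$, we may take $v^0=u_0$.

\medskip\noindent\textbf{1.} \emph{The semi-discrete scheme.}
We may assume that the data are smooth, mollifying $F_i$ in the direction $(1,1)$ to
keep it consistent. For fixed $h$, the scheme is a Lipschitz ODE in $L^1$ and is
stable under this approximation. We apply Lemma \ref{lem:kuz} with $(F,S)=(f,\triangle
A(u))$ and $(G,S')=(0,\mathcal S_h[v])$.

The discrete Laplacian is $\Levy^\nu$ with
$\nu=h^{-2}\sum_i(\delta_{he_i}+\delta_{-he_i})$, for which $Q_\nu=I$ and $b^\nu=0$.
By \eqref{Iloc}, the diffusion terms contribute at most
$2d\,h\eps^{-1}\|D^2A(u(t))\|_1$ to $\mathcal I$.

The convection terms are treated as in \cite{Kuz,CM}. Let $v_i=v(\cdot+he_i)$ and
$\mathcal Q_i(a,b;k)=F_i(a\vee k,b\vee k)-F_i(a\wedge k,b\wedge k)$. By monotonicity,
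\[
\sgn(k-v)\,D_i^-F_i(v,v_i)\le-D_i^-\mathcal Q_i(v,v_i;k).
\]
After a summation by parts, these terms contribute at most
\[
\sum_i\iint\Big(q_{f_i}(u,v)\,(\partial_i\phi_\eps-D_i^-\phi_\eps)
+\big(q_{f_i}(u,v)-\mathcal Q_i(v,v_i;u)\big)D_i^-\phi_\eps\Big)\dif x\dif y .
\]
This is at most $Ch\eps^{-1}|u_0|_{BV}$: integrate by parts in $x$ in the first term,
and use $|q_{f_i}(u,v)-\mathcal Q_i(v,v_i;u)|\le C|v_i-v|$ in the second. Lemmas
\ref{lem:kuz} and \ref{lem:hessian} now give $\|u-v\|_T\le C(\eps+h/\eps)$, and we
take $\eps=\sqrt h$.

\medskip\noindent\textbf{2.} \emph{The explicit scheme.}
Let $\mathcal M=I+\Delta t\,\mathcal S_h$, and let $\mathcal T(t)$ be the
semi-discrete flow. Since $\mathcal M$ is a contraction, the nonlinear Chernoff
inequality \cite{MO} states that
\[
\|\mathcal T(n\Delta t)\psi-\mathcal M^n\psi\|_1\le\sqrt n\,\|\mathcal M\psi-\psi\|_1 .
\]
By Lemma \ref{lem:hessian} on $(0,h)$, there is $t_0\le h$ such that $\psi=u(t_0)$
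satisfies $|DA(\psi)|_{BV}\le Ch^{-1/2}$. Then $\|\mathcal S_h[\psi]\|_1\le Ch^{-1/2}$,
and $\|\psi-u_0\|_1\le C\sqrt h$ by \eqref{time}. Consequently
\[
\|\mathcal T(n\Delta t)u_0-\mathcal M^nu_0\|_1\le C\sqrt h+C\sqrt{T\Delta t/h}
\le C\sqrt h .\qed
\]

\subsection{Proof of Theorem \ref{th:weak}}
It suffices to show that $\|u-v\|_T\le C\sqrt\eta$ whenever
$\zeta(\mu,\nu)<\eta^3\le1$. By truncation we may assume that $\mu$ and $\nu$ are
finite; no constant below depends on their masses. By \eqref{old}, replacing $A(\xi)$
by $A(\xi)+\eta\xi$ changes $u$ and $v$ by at most $C\sqrt\eta$. So we assume that
$A'\ge\eta$, and we fix
\[
\tau=\eta^3,\qquad\eps=\sqrt\eta .
\]
The resolvent $R=(I-\tau\Levy^\mu)^{-1}$ has the form
$R\theta=\int\theta(\cdot+z)\dif\pi(z)$ for a probability measure $\pi$. Let
$Y=(R-I)/\tau=\Levy^\mu R$. Up to a drift, $Y$ is a L\'evy operator with a finite
measure. Define $R'$, $\pi'$ and $Y'$ in the same way from $\nu$.

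\medskip\noindent\textbf{1.} \emph{Regularization.}
By Taylor's formula, for $\psi\in L^1\cap BV$,
\begin{equation}\label{moll}
\|Y(\psi*\phi_\eps)\|_1\le\|\Levy^\mu[\psi*\phi_\eps]\|_1
\le C\big(\|\psi\|_1+|\psi|_{BV}/\eps\big).
\end{equation}
Mollifying \eqref{eq:u} therefore gives
$\omega_u(\eta)\le C(\eps+\eta/\eps)\le C\sqrt\eta$.

Let $\bar u_0$ solve $\bar u_0-\eta YA(\bar u_0)=u_0$. In the unknown
$\bar u_0+\eta\tau^{-1}A(\bar u_0)$, this is a fixed point problem for a strict
contraction of $L^1\cap L^\infty$. By Kato's inequality, $u_0\mapsto\bar u_0$ is an
$L^1$ contraction. It commutes with translations, so it increases neither
$\|\cdot\|_1$ nor $|\cdot|_{BV}$. Mollifying and using \eqref{moll} again, we find
\[
\|\bar u_0-u_0\|_1\le C\sqrt\eta,\qquad\text{hence}\qquad
\|YA(\bar u_0)\|_1\le C\eta^{-1/2}.
\]
Let $\bar u$ be the Kruzhkov solution with flux $f$, source $YA(\bar u)$ and initial
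datum $\bar u_0$. By $L^1$ contraction, $t\mapsto\bar u(t)\in L^1$ is Lipschitz with
constant $\|f'\|_\infty|u_0|_{BV}+\|YA(\bar u_0)\|_1$. The equation then gives
\begin{equation}\label{Ybound}
\|YA(\bar u)\|_T\le C\eta^{-1/2},\qquad\omega_{\bar u}(\eta)\le C\sqrt\eta .
\end{equation}
Define $\bar v$ in the same way from $Y'$.

\medskip\noindent\textbf{2.} \emph{Comparison of $u$ and $\bar u$.}
Let $\tilde u=A^{-1}(RA(\bar u))$. Then
\[
YA(\bar u)=\frac{A(\tilde u)-A(\bar u)}\tau=\Levy^\mu[A(\tilde u)] .
\]
By \eqref{Ybound}, $\|\tilde u-\bar u\|_T\le C\tau\eta^{-3/2}=C\eta^{3/2}$. Moreover
$YA(\bar u)$ has the sign of $\tilde u-\bar u$, and
$b^\mu\cdot DA(\tilde u)\in L^1$. Hence for all $k$,
\begin{align*}
\sgn(\bar u-k)\,YA(\bar u)&\le\sgn(\tilde u-k)\,\Levy^\mu[A(\tilde u)]\\
&=\sgn(\tilde u-k)\,J^\mu A(\tilde u)+b^\mu\cdot D|A(\tilde u)-A(k)| .
\end{align*}
It follows that $\tilde u$ satisfies \eqref{kru} with flux $f-b^\mu A$ and source
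$J^\mu A(\tilde u)$, up to the additional terms given by
\[
E_k=|\tilde u-k|-|\bar u-k|,\qquad E_k'=q_f(\tilde u,k)-q_f(\bar u,k).
\]
Apply Lemma \ref{lem:kuz} to $u$ and $\tilde u$, with $\kappa=C\eta^{3/2}$ and
$\delta=\eta$. Here $\mathcal I\le0$, by \eqref{kato} with $z=z'$. We obtain
$\|u-\bar u\|_T\le C\sqrt\eta$. In the same way, $\|v-\bar v\|_T\le C\sqrt\eta$.

\medskip\noindent\textbf{3.} \emph{Comparison of $\bar u$ and $\bar v$.}
For this pair,
$\mathcal I=\tau^{-1}\big(\int\varphi\dif\pi-\int\psi\dif\pi'\big)$, where
\[
\varphi(z)=\big\langle\sigma\big(A(\bar u(x+z))-A(\bar u(x))\big)\big\rangle,\qquad
\psi(z')=\big\langle\sigma\big(A(\bar v(y+z'))-A(\bar v(y))\big)\big\rangle .
\]
Both functions are bounded by $C$. Integrating Lemma \ref{lem:kato} against
$A'(\xi)\dif\xi$ gives $p\in\R^d$ and $L=C/\eps$ such that
\[
\varphi(z)-\psi(z')\le p\cdot(z-z')+L|z-z'|^2\qquad\text{for all }z,z' .
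\]
Define
\[
\varphi^*(x)=\sup_z\big\{\varphi(z)+p\cdot(x-z)-2L|x-z|^2\big\},\quad
\psi_*(x)=\inf_z\big\{\psi(z)+p\cdot(x-z)+2L|x-z|^2\big\}.
\]
Then $\varphi\le\varphi^*\le\psi_*\le\psi$, and $\varphi^*+2L|\cdot|^2$ and
$-\psi_*+2L|\cdot|^2$ are convex. For such a pair, Ilmanen's lemma \cite{Ber}
provides $\vartheta\in C^{1,1}$ with $\varphi^*\le\vartheta\le\psi_*$ and
$|D^2\vartheta|\le C_dL$. In particular $|\vartheta|\le C$, and
\[
\mathcal I\le\tau^{-1}(R-R')\vartheta(0).
\]
The identity $R-R'=\tau R(\Levy^\mu-\Levy^\nu)R'$ shows that
$|(R-R')\theta|\le\tau\,\zeta(\mu,\nu)\|\theta\|_{C^3_b}$. For $0<\lambda\le1$, the
function $\theta=\vartheta*\phi_\lambda$ satisfies
$|\theta-\vartheta|\le C\lambda^2/\eps$ and
$\|\theta\|_{C_b^3}\le C/(\eps\lambda)$. With $\lambda=\eta^2$ we get
\[
\mathcal I\le\frac C\eps\Big(\frac{\lambda^2}\tau+\frac{\eta^3}\lambda\Big)
\le C\sqrt\eta .
\]
Lemma \ref{lem:kuz} gives $\|\bar u-\bar v\|_T\le C\sqrt\eta$, and the proof is
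complete. \qed

\appendix
\section{Proof of Theorem \ref{th:opt}}

\noindent\textbf{1.} \emph{An explicit solution of the local equation.}
Let $f$ be $6$-periodic and affine between consecutive integers, with values
$0,0,2,1,1,2,0$ at $0,1,\dots,6$. Let $A(0)=0$, and let $A'$ be $6$-periodic with
$A'=\one_{(3,4)}$ on $(0,6)$. For an integer $N\ge1$, define
\[
U(x)=\begin{cases}0,&x<0,\\ 6j+3+(x-j),&j<x<j+1,\ 0\le j<N,\\ 6N,&x>N,\end{cases}
\quad
V(x)=\begin{cases}6N-1,&x<0,\\ U(N-x),&0<x<N,\\ 2,&x>N.\end{cases}
\]
The functions $A(U)$ and $A(V)$ are Lipschitz, with $f(U)-A(U)'=0$ and
$f(V)-A(V)'=2$. Hence
\begin{align*}
q_f(U,k)-|A(U)-A(k)|'&=-\sgn(U-k)\,f(k),\\
q_f(V,k)-|A(V)-A(k)|'&=\sgn(V-k)\,(2-f(k)).
\end{align*}
Both expressions are nonincreasing in $x$, because $U$ is nondecreasing, $V$ is
nonincreasing and $0\le f\le2$. So $U$ and $V$ are stationary entropy solutions. For
$X>N+2T$, set
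\[
u(x,t)=\begin{cases}U(x),&x<X-2t,\\ V(x-X-1),&X-2t<x<X+N+2+t,\\ 0,&x>X+N+2+t.\end{cases}
\]
The function $A$ is constant across the two moving jumps. The first jump, from $6N$
to $6N-1$, is a contact discontinuity of speed $-2$. The second, from $2$ to $0$, is
a shock of speed $1$, and it is admissible since $f(k)\le k$ on $[0,2]$. Thus $u$ is
the entropy solution of \eqref{eq:loc} with $u_0=u(\cdot,0)$, and
$|u_0|_{BV}=12N$.

\medskip\noindent\textbf{2.} \emph{Proof of} (i).
Take $N=T=1$ and $X=4$, and let $s=2-\alpha$ be small. Let $v\ge0$ be the solution
for the fractional L\'evy measure truncated at $\rho<s^{1/4}$. We denote this measure
by $\nu$ and set $\theta=\|u-v\|_T$. We may assume that $\theta\le s^{1/2}$, since
otherwise there is nothing to prove.

Subtract \eqref{kru} with $k=1$ from the equation for $v$. Since $f=A=0$ on $[0,1]$,
this gives
\[
\partial_t(v\wedge1)\ge\one_{v<1}\int A(v(x+z,t))\dif\nu(z).
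\]
Let $x=-r$ with $s^{1/4}\le r\le1/2$. Since $A(u(y,t))=y$ for $y\in(0,1)$,
\[
\int_r^{2r}A(v(y,t))\dif y\ge\tfrac32r^2-\theta\ge\tfrac12r^2 .
\]
On $[2r,3r]$ the density of $\nu$ is at least $csr^{s-3}\ge csr^{-3}/2$. So
$\partial_t(v\wedge1)\ge c\,\one_{v<1}\,s/|x|$ at these points $x$, with a new
constant $c>0$. For $x<0$ we have $u=0$, and therefore $\{x<0:v(x,t)\ge1\}$ has
measure at most $\theta$. It follows that
\[
\theta\ge\int_{-1/2}^{-s^{1/4}}v(x,1)\wedge1\dif x
\ge cs\Big(\ln\frac1{2s^{1/4}}-\theta s^{-1/4}\Big)\ge\frac c5\,s\,|\ln s|
\]
for small $s$. Now let $\rho\downarrow0$.

\medskip\noindent\textbf{3.} \emph{A lower bound for the discrete Laplacian.}
Take $N\ge6$, $T=N^2$ and $X=10^4N^2$. Let $v$ be the solution of \eqref{eq:v} with
$(g,B,v_0)=(f,A,u_0)$ and $\nu=(\delta_6+\delta_{-6})/36$. Then $0\le v\le6N$. We
claim that
\begin{equation}\label{claim}
\theta:=\|u-v\|_T\ge N^2/20 .
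\end{equation}
We may assume that $\theta\le N^2$. Write $\mathsf D\psi=\psi(\cdot+6)-\psi$ and
$n=(\mathsf Dv/6-1)^+$. Let $\chi$ equal $1$ on $[-6,N]$, vanish outside
$[-6-N,2N]$, and be affine in between. Then
\[
\int\chi\,\frac{\mathsf Du}6\dif x=6N,\qquad
\Big|\int\chi\,\frac{\mathsf D(v-u)}6\dif x\Big|\le\frac\theta N\le N,\qquad
\int\chi\dif x\le3N .
\]
Thus $\int\chi n\dif x\ge2N$, and the Cauchy--Schwarz inequality gives
$\int_{-2N}^{2N}n^2\dif x\ge N$ at all times.

Choose a test function $0\le\varphi\le1$ that equals $1$ on $[-2N,2N]$, is supported
in $\{|x|\le3000N^2\}$, and satisfies $|\varphi'|\le\iota:=10^{-3}N^{-2}$. We test
\eqref{kru} for $v$ against $\varphi$, with $k\in\{6,12,\dots,6(N-1)\}$. Where
$\varphi'\ne0$ we have $f(u)=f(k)=0$, so that $|q_f(v,k)|\le2|v-u|$. The flux term is
therefore at most $2\iota\theta$. With $\sigma_k=\sgn(v-k)$, the source term is
\[
-\frac1{36}\int\mathsf D(\varphi\sigma_k)\,\mathsf DA(v)\dif x
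\le-\frac1{36}\int\varphi\,\mathsf D\sigma_k\,\mathsf DA(v)\dif x+12N\iota .
\]
The product $\mathsf D\sigma_k\,\mathsf DA(v)$ is nonnegative. Where $n>0$, we have
$\mathsf DA(v)\ge n$, and at least $n$ of our values of $k$ lie strictly between
$v(x)$ and $v(x+6)$. Hence $\sum_k\mathsf D\sigma_k\,\mathsf DA(v)\ge2n^2$, and
\[
\frac{\mathrm d}{\mathrm dt}\sum_k\int|v-k|\,\varphi\dif x
\le-\frac N{18}+N\iota\,(2N^2+12N)\le-\frac N{20}.
\]
Since $u(T)=u_0$ on the support of $\varphi$, the sum decreases by at most $N\theta$
between the times $0$ and $T$. This proves \eqref{claim}.

\medskip\noindent\textbf{4.} \emph{Proof of} (ii) \emph{and} (iii).
Set
\[
\hat u(x,t)=\frac{u(N^2x,N^2t)}N,\qquad\hat f=\frac{f(N\,\cdot)}N,\qquad
\hat A=\frac{A(N\,\cdot)}N,
\]
and rescale $v$ like $u$. Then $\hat u$ and $\hat v$ solve \eqref{eq:loc} and
\eqref{eq:v} on $(0,1)$, with flux $\hat f$, diffusion function $N^{-2}\hat A$, and
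measure $\nu_h=h^{-2}(\delta_h+\delta_{-h})$ for $h=6N^{-2}$. The quantities
$\|\hat f'\|_\infty$, $\|\hat A'\|_\infty$, $\|\hat u_0\|_1$ and $|\hat u_0|_{BV}$ are
bounded independently of $N$. By \eqref{claim},
\[
\|\hat u-\hat v\|_{C([0,1];L^1)}\ge\frac1{20N}=c\sqrt h,
\]
which proves (ii).

For (iii), use the data $(\hat f,\hat A,\hat u_0)$ with the measures
$\mu=N^{-2}\nu_h$ and $\nu=N^{-2}\nu_{h'}$, where $h'<h$. The first solution is
$\hat v$. The second tends to $\hat u$ as $h'\downarrow0$, by Theorem \ref{th:local}.
So their distance is at least $1/(21N)$ for small $h'$. On the other hand, Taylor's
formula gives $\zeta(\mu,\nu)\le CN^{-2}h\le CN^{-4}$. \qed

\end{document}
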